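# Heights of points of low degree on $X_1(p)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\varepsilon>0$ and let $p$ be a large prime. We prove that every non-cuspidal point of $X_1(p)$ of degree $d\le p^{1-\varepsilon}$ has $j$-height at most $d\,p^{1+\varepsilon}$. The result is unconditional and allows no exceptional point. The main tool is an inequality of Vojta type on the square of $X_1(p)$, valid for points of comparable heights and without exceptional curves. As a consequence, the order of a torsion point of prime order on an elliptic curve over a field of degree $d$ is $O(d^{1+\varepsilon})$, unless the height of the curve lies between $d$ and $d^{3+\varepsilon}$. It is $O(d^{2+\varepsilon})$ in all cases.

Mathematics Subject Classification: 11G18 (primary), 14G40, 14G05 (secondary).

## 1. Introduction

Let $X$ be a modular curve over $\mathbb Q$ and $x$ an algebraic point of degree $d$ on it. The sum $P$ of the conjugates of $x$ is a rational divisor, so its image in the winding quotient of the jacobian has height zero. Parent [Pa] proposed to convert this vanishing into a bound for the $j$-height of $x$ which is polynomial in the level. Assuming Brumer's conjecture, he obtained $O(p^5\log p)$ for the quadratic points of $X_0(p)$ which do not come from $X_0^+(p)(\mathbb Q)$.

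We carry out this program on $X_1(p)$, for degrees almost as large as $p$. That is the range relevant to the torsion of elliptic curves. By Merel's theorem [Me], $p$ is bounded in terms of $d$, and Oesterlé's bound is $(3^{d/2}+1)^2$. The recent proof of Merel's theorem by Yap [Ya] leads to similar estimates. A polynomial bound is conjectured in [CCS], and Hindry and Silverman [HS] asked whether $O(d\log\log d)$ holds. For curves without complex multiplication, a bound $O(d^4)$ is contained in an announcement of Alpöge, reported in [Tu, §1.4]. We use neither that announcement nor the announced proofs of Vojta's conjecture.

Write $h(x)$ for the absolute logarithmic height of $j(x)$. Our main result is the following (see Theorem 6.2).

**Theorem 1.1.** *Let $\varepsilon>0$ and let $p$ be a prime, large in terms of $\varepsilon$. Every non-cuspidal point $x$ of $X_1(p)$ of degree $d\le p^{1-\varepsilon}$ satisfies*
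$$p^2/d\ \ll\ h(x)\ \le\ d\,p^{1+\varepsilon}.$$

The range of degrees is essentially the largest possible, since for $p\equiv1\bmod 3$ there is a point of degree $(p-1)/3$ with $j=0$. The theorem gives the expected exponent $1+\varepsilon$ for prime torsion outside a window of heights (Corollary 6.3). We fall short of that exponent for all elliptic curves: inside the window we only obtain $2+\varepsilon$.

The lower bound is an instance of Runge's method, in the manner of Bilu and Parent [BP]. For the upper bound we avoid the $d$-th symmetric power and stay on $X\times X$. We first use the winding quotient to prove that $P$ has small Néron–Tate height in the *whole* jacobian. This forces the conjugates of $x$ to make obtuse angles, with cosine about $-1/d$ on average. We then show that such angles cannot occur when $h(x)$ is large.

Both steps rest on Theorem 4.3, whose divisors are those of Vojta [Vo], twisted by Hecke operators. As in the work of Yu, Yuan and Zhou (see [Yu2]), small sections come from Yuan's bigness theorem. The lemmas of Roth and Dyson, which require very unequal heights, are replaced by the fact that all curves of small degree on $X\times X$ are fibres or Hecke correspondences. Its proof combines Abramovich's gonality bound [Ab] with a characterization of special curves by Hecke operators, an idea found in Edixhoven's work [Ed].

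The article is organized as follows. Section 2 studies curves on $X\times X$. Section 3 estimates Green functions and proves the lower bound. Section 4 establishes the inequality of Vojta type. Section 5 constructs the Hecke operator to which we apply it. Section 6 concludes.

**Convention.** The prime $p$ is always large. Implied constants, and constants called $C$, are absolute unless indicated otherwise. A factor $p^{o(1)}$ is $O_\eta(p^\eta)$ for every $\eta>0$.

## 2. Curves on the square of $X_1(p)$

### 2.1. Notation and Hecke operators

From now on $X=X_1(p)$, with the model over $\mathbb Q$ which classifies elliptic curves with a point of order $p$. The map $j$ has degree $n=(p^2-1)/2$, and the genus is $g=n/12+O(p)$. There are $(p-1)/2$ rational cusps of width $p$, which we call *wide*, and $(p-1)/2$ cusps of width $1$. The group $G=(\mathbb Z/p)^\times/\pm1$ acts by the diamond operators $\langle b\rangle$.

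By Manin–Drinfeld, all cusps have the same class $\xi$ in $\mathrm{Pic}(X)\otimes\mathbb Q$. The canonical class is $(2g-2)\xi$. For a divisor $D$ put $[D]=D-(\deg D)\xi$, an element of $J(\overline{\mathbb Q})\otimes\mathbb R$, where $J$ is the jacobian. The Néron–Tate pairing $\langle\,,\rangle$ is normalized as the opposite of the absolute Arakelov intersection pairing, and $\|\cdot\|$ is its norm.

Let $\mathcal F$ be the basis of newforms $f=\sum a_m(f)q^m$ of $S_2(\Gamma_1(p))$, with characters $\chi_f$. The real Hecke algebra $\mathbb T_{\mathbb R}$ consists of the functions $t$ on $\mathcal F$ with $t(\bar f)=\overline{t(f)}$. Put $|t|^2=\sum_f|t(f)|^2$. For a subgroup $H\subset G$, let $e_H$ be the average of the $\langle b\rangle$, $b\in H$.

One has $\mathrm{End}_{\mathbb Q}(J)\otimes\mathbb Q=\mathbb T_{\mathbb Q}$ by [Ri]. Kato's theorem [Ka, Corollary 14.3] implies:
$$\text{if } t(f)=0 \text{ whenever } L(f,1)=0,\text{ then } t\cdot (J(\mathbb Q)\otimes\mathbb R)=0.\tag{1}$$

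Let
$$T_M^0=\sum_{e^2\mid M,\ p\nmid e}\mu(e)\langle e\rangle T_{M/e^2}$$
be the correspondence given by cyclic isogenies of degree $M$ which do not kill the marked point. Its degree is denoted $\psi(M)$, and $\psi(M)\ge M$.

Summing the Eichler–Selberg formula [CS, §12.4] over the characters gives, for every $\eta>0$,
$$\sum_f\chi_f(b)a_M(f)=g\,\delta(M,b)+O_\eta\Big(M^\eta\Big(M+p\sqrt M\,\nu(M,b)+p\!\!\sum_{\substack{uv=M\\ v\equiv\pm bM}}\!\!\min(u,v)\Big)\Big).\tag{2}$$
Here $p\nmid M$ and congruences are modulo $p$. We have written $\delta(M,b)=1$ if $M=c^2$ with $bc\equiv\pm1$, and $\delta(M,b)=0$ otherwise. The number $\nu(M,b)$ counts the integers $\tau$ with $\tau^2<4M$ and $\tau\equiv\pm(b^{-1}+bM)$. For all $M$, divisible by $p$ or not, the error term is
$$O_\eta\big(M^\eta(M+p\sqrt M)\big).\tag{3}$$

The linear form $\langle b\rangle T_M\mapsto\delta(M,b)$ picks out the coefficient of the identity correspondence. For the pairing it defines, the $\langle b\rangle T^0_M$ with $p\nmid M$ are therefore orthogonal, of square norm $\psi(M)$.

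### 2.2. Curves of small degree

Let $F_1,F_2$ be the classes of the fibres of the two projections of $X\times X$. A curve $\Gamma\subset X\times X$ has degrees $k_i=\Gamma\cdot F_i$ and induces an endomorphism $s_\Gamma$ of $J$. We also denote by $t\in\mathbb T_{\mathbb R}$ the numerical class with degrees $(0,0)$ and endomorphism $t$. Thus
$$\big(a(F_1+F_2)+t\big)\cdot\Gamma=a(k_1+k_2)-\mathrm{Tr}(t\,s_\Gamma^*),\qquad t^2=-2|t|^2,$$
where the trace is taken on $H^1(X,\mathbb R)$.

A *Hecke curve* is the image of the graph of an element of $\mathrm{GL}_2(\mathbb Q)^+$. Its two degrees have a common value $k(\Gamma)$. By the Iwahori decomposition at $p$, a Hecke curve is either some $\langle b\rangle T_M^0$ or its transpose (*first kind*), or the composition of one of these with the Fricke involution (*second kind*). An operator of the second kind maps $f$ to a multiple of $\bar f$.

**Proposition 2.1.** *Let $\Gamma\subset X\times X$ be a $\mathbb Q$-irreducible curve whose components are neither fibres nor Hecke curves. Then $k_1,k_2\ge 7n/4800$.*

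**Proof.** By symmetry we may suppose $6k_1<7n/800$. Then $6k_1$ is smaller than the gonality of $X$ [Ab]. As $s_\Gamma$ commutes with $T_2$, the effective divisors
$$\Gamma(T_2x)+T_2\Gamma(x')\quad\text{and}\quad T_2\Gamma(x)+\Gamma(T_2x')$$
are linearly equivalent for all $x,x'$. They have degree $6k_1$, so they are equal. Hence $\Gamma(T_2x)-T_2\Gamma(x)$ does not depend on $x$. It is zero, because neither term has a fixed part.

Put $\Gamma_0=(j\times j)(\Gamma)$. It follows that if $(u,v)\in\Gamma_0$ and $u'$ is $2$-isogenous to $u$, then $(u',v')\in\Gamma_0$ for some $v'$ which is $2$-isogenous to $v$. Apply this repeatedly, with $u=j(z)$ and $u'=j(2z)$, to the finitely many branches $(j(z),j(w(z)))$ of $\Gamma_0$ near $z=i\infty$. Some branch recurs, so that
$$w(2^rz)=\gamma\, w(z)\quad\text{with } r\ge1,\ \gamma\in\mathrm{GL}_2(\mathbb Q)^+.$$

If $j(w(z))$ remained bounded, we would have $w=w_0+cq^\alpha+\cdots$ with $c\ne0$ and $\alpha>0$. Comparing orders would give $2^r\alpha=\alpha$, which is absurd. So
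$$w=\alpha z+\beta+\sum_{\nu>0}c_\nu q^\nu,\qquad\alpha\in\mathbb Q_{>0},$$
and $\gamma$ is affine, of slope $2^r$. Comparing constant terms gives $\beta\in\mathbb Q$. Comparing the lowest powers of $q$ shows that all $c_\nu$ vanish.

Thus one component of $\Gamma$ is a Hecke curve. So are its Galois conjugates, a contradiction. $\Box$

For $t\in\mathbb T_{\mathbb R}$ define
$$A(t)=\max\Big(|t|,\ \sup_{\Gamma\text{ Hecke}}\frac{\mathrm{Tr}(t\,s_\Gamma^*)}{k(\Gamma)}\Big).$$
The supremum involves no absolute value.

**Corollary 2.2.** *There is an absolute constant $C_0$ such that $\frac a2(F_1+F_2)+t$ is nef whenever $a\ge C_0A(t)$.*

**Proof.** The class is Galois invariant, so it suffices to test it on $\mathbb Q$-irreducible curves. Fibres and Hecke curves cause no difficulty. For any other $\Gamma$, the discriminant of the first projection $\Gamma\to X$ has degree
$$2k_1k_2-2|s_\Gamma|^2+(2g-2)k_2\ge0.$$
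Proposition 2.1 then gives $|s_\Gamma|\ll\sqrt{k_1k_2}$, and we conclude by Cauchy–Schwarz. $\Box$

**Lemma 2.3.** *Let $H\subset G$ be a subgroup.*

*(a) One has $A(-e_H)\le p^{1+o(1)}$.*

*(b) Suppose that for all characters $\chi$, all $b$ and all $N<p^2$,*
$$\sum_{\chi_f=\chi}|t(f)|^2\le p^{1+o(1)},\qquad \Big|\sum_ft(f)\overline{\chi_f(b)a_N(f)}\Big|+\Big|\sum_ft(f)\chi_f(b)a_N(f)\Big|\le p^{1+o(1)}N.\tag{4}$$
*Then $A(\pm te_H)\le p^{1+o(1)}$.*

**Proof.** Only the forms with $f=\bar f$ contribute to the trace against a curve of the second kind. They have $\chi_f^2=1$, so there are $O(p)$ of them. Since $s_\Gamma$ has operator norm at most $k(\Gamma)$, this settles the second kind in both cases.

For $N\ge p^2$, Deligne's bound and Cauchy–Schwarz give the second inequality of (4), for $t$ and also for $e_H$. Now (b) follows by averaging over $H$ and expanding $T^0_M$. For (a) use (3). The main terms cancel in the trace of $\langle b\rangle T_M^0$ unless $M=1$, and in that case they have the favourable sign. $\Box$

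## 3. Green functions and heights

### 3.1. A lower bound for Green functions

We use adelic line bundles in the sense of Zhang [Zh1], [Zh2]. For a place $v$ of $\mathbb Q$, put $\lambda_v=\log^+|j|_v$. Let $\bar\xi$ be $\frac1n j^*\mathcal O(1)$ with the Weil metric. Its height is $h/n$, it vanishes at the cusps, and $\bar\xi^2=0$. Its curvature $\mu_v$ is a probability measure on the complex or Berkovich curve.

Let $i_v(x,y)$ be the symmetric Green function attached to $\mu_v$. It has a positive logarithmic singularity on the diagonal, and $\int i_v(x,\cdot)\,d\mu_v=0$. For $v\ne p,\infty$ it is the local intersection number on the smooth model, so it is nonnegative. The theorem of Faltings and Hriljac gives, for $x\ne y$,
$$\langle[x],[y]\rangle=\frac{h(x)+h(y)}n-\sum_v i_v(x,y),\tag{5}$$
where local terms are averaged over the conjugates of the pair. If $e_c$ denotes the width of the cusp $c$, then
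$$\sum_c e_c\,i_v(x,c)=\lambda_v(x),\tag{6}$$
since both sides have the same Laplacian and the same mean.

**Lemma 3.1.** *For $v\in\{p,\infty\}$ one has $i_v\ge-C(\log p)/n$. Moreover, $i_p(x,y)\ll(\log p)/p$ if $y$ lies on the reduction graph.*

**Proof.** By [DR, V.2], the reduction graph at $p$ has two vertices, which carry $\mu_p$. They are joined by $p/12+O(1)$ edges of length $O((\log p)/p)$. This gives the last assertion. The function $i_p$ is superharmonic in each variable away from the two vertices, so its minimum is attained at a pair of vertices. There it is bounded in absolute value by the resistance between them, which is $O((\log p)/p^2)$.

Similarly, the minimum of $i_\infty$ is attained where $|j(x)|=|j(y)|=1$. Let $K_r$ be the hyperbolic heat kernel of $Y_1(p)$ at time $r$, and put
$$\mathcal G=2\pi\int_0^\infty(K_r-\mathrm{vol}^{-1})\,dr .$$
Then
$$i_\infty(x,y)=\mathcal G(x,y)-\int\mathcal G(x,\cdot)\,d\mu_\infty-\int\mathcal G(\cdot,y)\,d\mu_\infty+\iint\mathcal G\,d\mu_\infty d\mu_\infty.\tag{7}$$
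The three integrals are $1/n$ times their analogues in level one, so they are $O(1/n)$ at the points considered.

At those points $K_1(x,x)=O(1)$, again by comparison with level one. Selberg's bound $3/16$ for the spectral gap therefore gives $|K_r(x,y)-\mathrm{vol}^{-1}|\ll e^{-3r/16}$ for $r\ge1$. Using this for $r\ge11\log p$, and $K_r\ge0$ for smaller $r$, we obtain $\mathcal G\ge-C(\log p)/n$. $\Box$

With (5), this yields the following form of Mumford's inequality:
$$\langle[x],[y]\rangle\le\frac{h(x)+h(y)+C\log p}{n}\qquad(x\ne y).\tag{8}$$

### 3.2. Runge's method

**Proposition 3.2.** *Let $x$ be a non-cuspidal point of degree $d\le p^{1-\varepsilon}$, with $p$ large in terms of $\varepsilon$. Then $j(x)$ is not an algebraic integer, and $h(x)\gg p^2/d$.*

**Proof.** Let $v\in\{p,\infty\}$. The locus $|j|_v>2000$ (for $v=\infty$), or $|j|_v>1$ (for $v=p$), is a disjoint union of discs, one around each cusp. Call the centre of the disc containing a point $y$ *exceptional for $y$*, if there is such a disc.

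By (6), Lemma 3.1 and the maximum principle on that disc, the sum of the $e_ci_v(y,c)$ over the non-exceptional cusps is bounded above by a constant. Hence
$$\sum_{c\text{ not exceptional}}e_c\big(i_v(y,c)+C(\log p)/n\big)\ll\log p,$$
and all terms are nonnegative.

Sum over the two places $v$ and over the $d$ conjugates $y$ of $x$. At most $2d$ cusps are exceptional for one of them. So there is a wide cusp $c$ with
$$\sum_y\big(i_p(y,c)+i_\infty(y,c)\big)=O\big(d(\log p)/n\big).$$
Since $[c]=0$, formula (5) gives
$$\sum_y\sum_{v\ne p,\infty}i_v(y,c)=\frac dn\big(h(x)+O(\log p)\big).$$
As $c$ is rational, the left side is the logarithm of a positive integer.

If that integer is at least $2$, both assertions follow. Otherwise $h(x)\ll\log p$. But by Gaudron and Rémond [GR], an elliptic curve over a field of degree $d$ has $O(d\max(1,h_F,\log d))$ rational torsion points, where $h_F$ is its stable Faltings height. This would give $p\ll d\log p$, which is false. $\Box$

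### 3.3. The $j$-height and the Néron–Tate height

**Lemma 3.3.** *Let $H\subset G$ have order $s$. If $h(x)\ge C_1p\log p$, with $C_1$ a suitable absolute constant, then $s\|e_H[x]\|^2\ge h(x)/7$.*

**Proof.** Let $g_H$ be the genus of $X/H$, and $R$ the ramification divisor of $X\to X/H$. The function $s\|e_H[x]\|^2$ is the Néron–Tate height of the image of $x$ on $X/H$. It is attached to a semipositive adelic bundle on $X$, of class $2sg_H\xi-[R]$, with curvatures $\nu_v$, say. It vanishes at any cusp $c$. Consequently
$$s\|e_H[x]\|^2=\frac{2sg_H}{n}h(x)+\langle[R],[x]\rangle-\sum_v\int\big(i_v(x,\cdot)-i_v(c,\cdot)\big)\,d\nu_v .$$
Here $2sg_H/n=1/6+O(1/p)$.

The integrals vanish for $v\ne p,\infty$. The integral at $p$ is at most $O(p\log p)$, by Lemma 3.1.

At infinity, $\nu_\infty\ll n\mu_{\rm hyp}$, where $\mu_{\rm hyp}$ is the hyperbolic probability measure. This is the uniform bound of [JK] for the Bergman kernel of $X/H$. By (7),
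$$\int i_\infty(x,\cdot)\,d\mu_{\rm hyp}\ll\frac{\log(2+\lambda_\infty(x))}n .$$
Together with Lemma 3.1, this bounds the archimedean integral from above by $O(\log p+\log h(x))$.

Finally, $R$ is the pull-back of a combination, with bounded coefficients, of the elliptic points of $X_0(p)$. Those have Néron–Tate height $O(\log p)$ by [MU, p. 673]. So $\|[R]\|^2\ll p\log p$, and
$$|\langle[R],[x]\rangle|\ll\sqrt{p\log p}\ \|e_H[x]\|.$$
The lemma follows. $\Box$

Put $\omega_f^{-1}=4\pi\int_X|f|^2\,dx\,dy$. By [HL], $\omega_f=p^{-2+o(1)}$. Let $\mu_f$ be the probability measure proportional to $|f|^2dx\,dy$. Then
$$\int\lambda_\infty\,d\mu_f\le p^{o(1)}.\tag{9}$$
Indeed, by Parseval's formula at the cusps, the set of points whose image in the standard fundamental domain has imaginary part larger than $Y\ge1$ has mass
$$\ll p\,\omega_f\sum_m\frac{|a_m(f)|^2}{m}e^{-4\pi mY/p}\le p^{o(1)}\,Y^{-1}e^{-Y/p}.$$

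## 4. A Vojta inequality without exceptional set

For $t\in\mathbb T_{\mathbb Q}$, let $\bar t$ be the adelic $\mathbb Q$-line bundle on $X\times X$ pulled back from the Poincaré bundle, whose height at $(x,y)$ is $-\langle t[x],[y]\rangle$. Its numerical class is $t$. Let $\bar\Theta_t$ be the bundle on $X$ whose height is $\|t[x]\|^2$. Write $\bar\xi_1,\bar\xi_2$ for the two pull-backs of $\bar\xi$, and put
$$\bar V=\bar V(a,t)=a(\bar\xi_1+\bar\xi_2)+\bar t .$$
Intersection numbers extend to real $a$ and $t$ by multilinearity.

### 4.1. Intersection numbers and small sections

**Lemma 4.1.** *(a) One has $\bar V^3=\bar t^{\,3}+O(p^{o(1)}a|t|^2/n)$.*

*(b) If $H\subset G$ has order $s$, then $\bar e_H^{\,3}\le p^{2+o(1)}/s^2$.*

**Proof.** Compute intersections with $\bar\xi_1$ by means of the section whose divisor is cuspidal and whose Green functions are $\lambda_v/n$. The bundle $\bar t$ is trivial on $\{c\}\times X$. At finite places, the relevant measures are supported on the product of the reduction graphs, where $\lambda_v=0$. At infinity, $c_1(\bar t)^2$ projects to $-2\sum|t(f)|^2\mu_f$, while $c_1(\bar t)c_1(\bar\xi_2)=0$. Thus
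$$\bar\xi_1\bar\xi_2\bar t=0,\qquad \bar\xi_i\bar t^{\,2}=-\frac2n\sum_f|t(f)|^2\int\lambda_\infty\, d\mu_f .$$
As $\bar\xi_i^{\,2}$ is numerically trivial, (a) follows from (9).

For (b), let $\bar\Delta$ and $\bar\Theta$ be the analogues, for the curve $X/H$, of $\bar t$ and $\bar\Theta_t$ with $t=1$. Let $\omega$ be the admissible dualizing sheaf of $X/H$, and $z$ the difference between the class of a cusp and $\omega/(2g_H-2)$.

By [Zh3, Theorems 1.3.1 and 2.3.5], $\bar\Delta^3$ is the height of the Gross–Schoen cycle. It equals $\frac{2g_H+1}{2g_H-2}\omega^2$, plus an absolute multiple of $(g_H-1)\|z\|^2$, minus a sum of local invariants which are nonnegative ([Zh3], [Ci]). On the other hand
$$\bar\Theta^2=\frac{g_H}{g_H-1}\omega^2+4(g_H-1)\|z\|^2,$$
and $\omega^2\ge0$. So $\bar\Delta^3\le C\,\bar\Theta^2$.

Let $\bar\xi_H$ be the analogue of $\bar\xi$ on $X/H$. The Hodge index theorem gives $\bar\Theta^2\le4g_H\,\bar\Theta\cdot\bar\xi_H$. The computation used for (a) gives $\bar\Theta\cdot\bar\xi_H\le p^{o(1)}$. Hence $\bar\Delta^3\le p^{2+o(1)}/s$. Since $s\,\bar e_H$ is the pull-back of $\bar\Delta$ by a map of degree $s^2$, we get (b). $\Box$

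For a space of sections endowed with its supremum norms, let $\chi$ denote the logarithm of the volume of the unit ball divided by the covolume of the lattice of integral sections. Yuan's theorem [Yu1, Theorem 2.2], extended to adelic metrics by passing to the limit, states that for nef $\bar L,\bar M$ on an arithmetic threefold,
$$\chi\big(H^0(m(\bar L-\bar M))\big)\ge(\bar L^3-3\bar L^2\bar M)\,m^3/6+o(m^3).$$
The metrics of $\bar V$ need not be semipositive. The next lemma shows that this causes no loss.

**Lemma 4.2.** *Suppose that $V$ is ample. For rational $\theta>0$, put $\bar V_\theta=\bar V+\frac\theta2\mathrm{pr}_1^*\bar\Theta_t$. Then, for sufficiently divisible $m$,*
$$\chi\big(H^0(m\bar V_\theta)\big)\ge\bar V_\theta^3\,m^3/6+o(m^3).$$

**Proof.** Put $\bar N=\bar\Theta_1/2\theta$. Then $\bar V_\theta+\mathrm{pr}_2^*\bar N$ is semipositive at every place. Indeed, it is the sum of $a(\bar\xi_1+\bar\xi_2)$ and of the bundle with height $\|\theta t[x]-[y]\|^2/2\theta$. As $V_\theta$ is ample, $\bar V_\theta$ itself is semipositive outside a finite set $S$ of places containing $p$ and $\infty$.

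Fix $\eta>0$. For large divisible $k$ there are sections $s_1,s_2$ of $kN$ such that, everywhere on the curve,
$$\big|\log\max(\|s_1\|_v,\|s_2\|_v)\big|\le\eta k\qquad(v\in S).$$
By weak approximation, it suffices to check this one place at a time.

- At a finite place, approximate the metric by that of a relatively ample model, and choose two sections without common zero on the special fibre.
- At infinity, approximate the metric by a Fubini–Study metric, and take two random real linear forms. The curve is covered by $O(k\delta^{-2})$ balls of radius $\delta$, of which $O(k^C\delta^{-1})$ meet the real locus. A union bound shows that both forms are nowhere simultaneously smaller than $\delta=k^{-C'}$, with positive probability, for $C'$ large.

Let $\bar M$ be the pull-back to $X\times X$, through the second factor, of $\frac1k(s_1:s_2)^*\mathcal O(1)$ with its Weil metric. It is nef, and $\bar M^2$ is numerically trivial. At places of $S$, its metric is within $\eta$ of that of $\mathrm{pr}_2^*\bar N$.

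We can therefore change the metrics of $\bar V_\theta$ by at most $\eta$ at the places of $S$, so as to obtain a bundle $\bar V'$ for which $\bar L=\bar V'+\bar M$ is everywhere semipositive. Rescaling the archimedean metric affects both sides of the desired inequality equally, so we may assume $\bar L$ nef. Then
$$\bar L^3-3\bar L^2\bar M=\bar V'^3,$$
and Yuan's theorem gives the inequality for $\bar V'$. Let $\eta$ tend to $0$. $\Box$

### 4.2. The inequality

**Theorem 4.3.** *Let $t\in\mathbb T_{\mathbb R}$ and $\max(1,C_0A(t))<a<p^3$. Let $h\ge\log p$. Let $Z\subset(X\times X)(\overline{\mathbb Q})$ be a finite Galois-stable set. Suppose that each projection of $Z$ has at most $n/4$ elements, all of height at most $h$ and with $j\ne0,1728,\infty$. Then*
$$\sum_{(x,y)\in Z}\langle t[x],[y]\rangle\ \le\ C\,\#Z\,\frac{ah}n-\frac{n^2}{3a^2}\,\bar V(a,t)^3 .\tag{10}$$
*If moreover $a>C_0A(-t)$, then*
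$$\sum_{(x,y)\in Z}\langle t[x],[y]\rangle\ \le\ C\,\#Z\,\frac{ah}n+p^{o(1)}\,\frac{n|t|^2}{a}.\tag{11}$$

**Proof.** By continuity we may take $a$ and $t$ rational. Put $\iota=a/n$. Let $E$ be the space of sections of $m\bar V_\theta$, and $E'\subset E$ the subspace of those which vanish to order at least $m\iota$ along $Z$. We shall let $m\to\infty$ and then $\theta\to0$. Terms written $O(\theta)$ may depend on all the other data.

*Step 1: all jets occur.* Blow up $Z$, with total exceptional divisor $\mathcal E$. We claim that $V-\iota\mathcal E$ is ample.

Let $D$ be the sum of the strict transforms of the fibres $\{x\}\times X$ which meet $Z$. There are at most $n/4$ of them. By Corollary 2.2, $V-\iota\mathcal E$ is the sum of $\iota D$, of $\frac a4(F_1+F_2)$ and of a nef class. It is thus big, and positive on every curve outside $D$ and $\mathcal E$. It has degree $\iota$ on the components of $\mathcal E$, and degree at least $a-\iota n/4$ on those of $D$. The claim follows from Nakai's criterion.

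For large $m$, the quotient $E/E'$ is therefore the full space of jets of order less than $m\iota$ along $Z$.

*Step 2: the subspace.* For roots of unity $\zeta,\zeta'$, the fibres $j^{-1}(\zeta)$ and $j^{-1}(\zeta')$ have class $n\xi$. So the mean $\bar V_\theta$-height on their product is $O(\theta)$. Such a product can be chosen disjoint from any given curve.

Hence every nonzero integral section has supremum norm at least $e^{-O(\theta)m}$. Minkowski's theorem gives
$$\chi(E')\le O(\theta)m^3+o(m^3).$$

*Step 3: local discs.* For $x$ in a projection of $Z$, put
$$r_v(x)=c_v\min\big(1,|j(x)|_v,|j(x)-1728|_v\big),$$
with $c_v=p^{-5}$ for $v\in\{2,3,p,\infty\}$ and $c_v=1$ otherwise. Then $j$ has an analytic section through $x$ over the open disc of centre $j(x)$ and radius $r_v(x)$.

This is clear at infinity, and it follows from tameness for $v\nmid6p$. For $v=\ell\mid6p$ we use the theorem of Dwork and Robba [DwR]: an étale cover of degree $n$ of an open $\ell$-adic disc splits over the concentric disc whose radius is smaller by a factor $\ell n$. Averaging over conjugates, we get
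$$\sum_v\log\big(1/r_v(x)\big)\ll h .$$

Consider the product of two such discs, centred at a point of $Z$. At a finite place, $\bar V_\theta$ has there a trivializing section of constant norm. Indeed $\lambda_v$ is constant, and an open disc maps into a coset of the formal group of $J$.

At infinity, the curvature of $\bar t$ comes from an invariant form on $J\times J$. Each disc is contained in an embedded disc $p^5$ times larger, so its Abel–Jacobi image has diameter $O(p^{-5})$ for the Hodge metric. As $|t|\le a<p^3$, there is a trivializing section whose norm has logarithm varying by $O(p^{-4})+O(\theta)$.

*Step 4: the quotient.* Filter $E/E'$ by leading monomials in the coordinates $j-j(x)$ and $j-j(y)$. By Step 1 there are $(m\iota)^2/2+O(m)$ graded pieces, each isomorphic to the fibre of $mV_\theta$ along $Z$. Cauchy's inequality on the discs of Step 3 bounds the norms of these isomorphisms. The slope inequality [Bo] then gives
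$$\chi(E/E')\le\frac{m^3\iota^2}2\sum_{(x,y)\in Z}\Big(\frac{a(h(x)+h(y))}n-\langle t[x],[y]\rangle+C\iota h+O(\theta)\Big)+o(m^3).$$
Now $\chi(E)=\chi(E')+\chi(E/E')+o(m^3)$. Comparing with Lemma 4.2 and passing to the limit proves (10).

*Step 5: the cubic term.* If $a>C_0A(-t)$, apply (10) to $-t$ and to the empty set. This gives $\bar V(a,-t)^3\le0$, so $-\bar t^{\,3}\le p^{o(1)}a|t|^2/n$ by Lemma 4.1(a). The same bound follows for $-\bar V(a,t)^3$, whence (11). $\Box$

## 5. A Hecke operator attached to the winding quotient

The aim of this section is the following statement. We write $\tau(M)$ for the number of divisors of $M$.

**Proposition 5.1.** *Let $\Sigma$ be a set of at most $\log_2p$ primes. Put $\beta(M)=2-\tau(M)$ if $M$ has no prime factor in $\Sigma$, and $\beta(M)=0$ otherwise. Put*
$$u=\sum_{M\le p/4}\frac{\beta(M)}{\psi(M)}\,T^0_M .$$
*There is $w\in\mathbb T_{\mathbb R}$, vanishing at all $f$ with $L(f,1)=0$, such that $t=u-w$ satisfies (4).*

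What matters for us is that $\beta(1)=1$ and $\beta(M)\le0$ for $M>1$. The operator $w$ is a corrected version of $2L(f,1)-L(f,1)^2$.

### 5.1. A twisted first moment

Let $\lfloor b\rceil$ be the least absolute value of an integer congruent to $b$ modulo $p$.

**Lemma 5.2.** *For $M\le p^3$ and $b$ prime to $p$,*
$$\sum_f\omega_fL(f,1)\chi_f(b)\overline{a_M(f)}=\mathbf 1_{b\equiv\pm1}+O\Big(\frac{M\log^2p}{p\,\lfloor b\rceil}\Big).\tag{12}$$
*If moreover $p\nmid M$, then*
$$\sum_f\omega_fL(f,1)\chi_f(b)a_p(f)\overline{a_M(f)}\ll1+\frac{M\log^2p}{p}.\tag{13}$$

**Proof.** With $e(z)=e^{2\pi iz}$, Petersson's formula reads
$$\sum_f\omega_f\chi_f(b)\overline{a_M(f)}\,f(z)=M\sum_\gamma\frac{e(M\gamma z)}{(cz+d)^2}.$$
Here $\gamma$ runs through the classes in $\Gamma_\infty\backslash\Gamma_0(p)$ whose lower row $(c,d)$ has $d\equiv\pm b$, and the sum is ordered by $c\ge0$.

Up to errors smaller than any power of $p$, we have $L(f,1)=2\pi\int f(iy)\,dy$, the integral being over $p^{-4}\le y\le p$. By Weil's bound for Kloosterman sums, we may also restrict to $c\le p^C$.

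The term $c=0$ contributes $\mathbf 1_{b\equiv\pm1}+O(Mp^{-4})$. Any other term contributes
$$\ll M\int_0^p\frac{dy}{c^2y^2+d^2}\ll M\min\Big(\frac1{c|d|},\frac p{d^2}\Big).$$
Summing over $c\equiv0$ and $d\equiv\pm b$ gives (12).

For (13), note that $a_p(f)L(f,1)$ is the sum of the similar integrals along the lines $\Re z=k/p$, $0\le k<p$. The terms with $c=0$ cancel, since $p\nmid M$. In the other terms, $d$ is replaced by $d'=d+ck/p$.

The equality $d'=0$ forces $c=p$ and $k\equiv\mp b$. It gives $O(1)$ terms, each the difference of two values of $e(M\gamma z)$, hence bounded. For fixed $c$ and $d'\neq0$ there are $O(1)$ pairs $(k,d)$ if $p^2\nmid c$, and $O(p)$ pairs if $p^2\mid c$. Summing as before gives (13). $\Box$

### 5.2. Proof of Proposition 5.1

Let $\alpha=\beta*\mu$ (Dirichlet convolution). Fix a smooth real function $W$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Put
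$$\rho_f(k)=\sum_{r\mid k}\mu(r)\chi_f(r)a_{k/r}(f),$$
$$w(f)=g\,\omega_fL(f,1)\sum_{l,e\ge1}\alpha(l)\,\overline{\chi_f(e)}\,\frac{\rho_f(le^2)}{le^2}\,W\Big(\frac{le^2}p\Big).$$
Clearly $w\in\mathbb T_{\mathbb R}$, and $w$ vanishes where $L(f,1)$ does.

**The quadratic means.** For fixed $\chi$, the large sieve [IK, Theorem 7.26] gives
$$\sum_{\chi_f=\chi}\Big|\sum_{m\le Y}c_m\frac{a_m(f)}{\sqrt m}\Big|^2\le(pY)^{o(1)}(p+Y)\sum|c_m|^2 .$$
This proves the first bound of (4) for $u$. Combined with the approximate functional equation, it also gives the standard fourth moment estimate
$$\sum_{\chi_f=\chi}|L(f,1+z)|^4\le p^{1+o(1)}(1+|z|)^C\qquad(0\le\Re z\le1).\tag{14}$$

The Dirichlet series of $\alpha$ is $2\Pi-\zeta\Pi^2$, where $\Pi(z)=\prod_{\ell\in\Sigma}(1-\ell^{-z})$. Hence
$$\sum_{l,e}\alpha(l)\overline{\chi_f(e)}\rho_f(le^2)(le^2)^{-1-z}$$
is a combination of two Euler products. Let $\Re z\ge\eta>0$. At $\ell\notin\Sigma$, their factors are respectively $1+O_\eta(\ell^{-1-\eta})$ and $1+a_\ell(f)\ell^{-1-z}+O_\eta(\ell^{-1-\eta})$. At $\ell\in\Sigma$ they are $1+O(\ell^{-1/2})$.

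So the series continues to $\Re z>0$, and on $\Re z=\eta$ it is $\ll_\eta p^{o(1)}(1+|L(f,1+z)|)$. Mellin inversion and (14) give the first bound of (4) for $w$.

It remains to prove the second bound of (4). Write
$$S_t(N,b)=\sum_ft(f)\overline{\chi_f(b)a_N(f)},\qquad N<p^2.$$
Recall that $a_m=\chi_f(m)\overline{a_m}$ for $p\nmid m$.

**The sums $S_w$.** For $k<p$, the Hecke relations give
$$\frac{\rho_f(k)}k\,\overline{a_N}=\frac1k\sum_{r\mid k}\mu(r)\sum_{r'\mid(k/r,N)}r'\,\chi_f(k/r')\,\overline{a_{kN/rr'^2}} .\tag{15}$$
Insert this in $S_w$, with $k=le^2$, and apply (12). In the main term, the sum over $r$ vanishes unless $r'=k$. The main term is therefore
$$g\sum_{le^2\mid N}\alpha(l)\,W(le^2/p)\,\mathbf 1_{eb\equiv\pm1}.$$
For $N\le p/4$ this equals
$$g\sum_{e^2\mid N}\beta(N/e^2)\,\mathbf 1_{eb\equiv\pm1}.\tag{16}$$
For $N>p/4$ it is at most $p^{1+o(1)}N$ in absolute value.

The error term is at most
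$$p^{1+o(1)}N\sum_{r'\mid N,\ r'<p}\ \sum_{le^2<p}\frac1{\lfloor le(br')^{-1}\rceil}\le p^{1+o(1)}N,$$
because each residue class contains $le$ for at most $p^{o(1)}$ pairs $(l,e)$.

**The sums $S_u$.** Expand $u=\sum c_{m,e}\langle e\rangle T_m$, with $m<p$ and $|c_{m,e}|\le p^{o(1)}/me^2$. The contribution of $\langle e\rangle T_m$ is the complex conjugate of
$$\sum_{r\mid(m,N)}r\sum_f\chi_f\Big(\frac{br}{em}\Big)\,a_{mN/r^2}(f).$$
Apply the trace formula. By the orthogonality noted after (3), the main terms add up to (16) when $N\le p/4$. For larger $N$, they are at most $p^{1+o(1)}N$ in absolute value.

If $N\ge p$, then (3) bounds the errors by
$$p^{o(1)}\sum_{m<p}\big(N+p\sqrt{N/m}\big)\le p^{1+o(1)}N.\tag{17}$$
If $N<p$, fix $e$ and $r$, and consider the three error terms of (2).

- The first contributes at most $p^{1+o(1)}N/e^2$, as in (17).
- In the second, the congruence is $\tau\equiv\pm(em/br+bN/er)$. So $\tau$ determines at most two values of $m<p$. The range $Y\le m<2Y$ thus contains $O(\sqrt{YN})$ pairs $(m,\tau)$, each contributing at most $p^{1+o(1)}\sqrt{N/Y}/e^2$.
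- In the third, $v\equiv\pm bN/er$. Write $v=v_1v_2$ with $v_1\mid m/r$ and $v_2\mid N/r$. Then $v_2$ determines at most two values of $v_1$. The sum of $rv/m$ over the multiples $m<p$ of $rv_1$ is $O(v_2\log p)$.

After summing over $e$ and $r$, each of the three contributes at most $p^{1+o(1)}N$. The terms (16) cancel in $S_u-S_w$, so $|S_t(N,b)|\le p^{1+o(1)}N$.

**The sums with $a_N$ in place of $\overline{a_N}$.** If $p\nmid N$, these are sums $S_t(N,b')$. Suppose $N=pN_1$, with $N_1<p$. For $u$ there is no main term, and (17) applies. For $w$, write $a_N=a_p\,\chi_f(N_1)\overline{a_{N_1}}$ and use (15) and (13). This gives the bound
$$p^{2+o(1)}\sum_{k<p}\ \sum_{r'\mid(k,N_1)}\Big(\frac{r'}k+\frac{N_1}p\Big)\le p^{2+o(1)}N_1=p^{1+o(1)}N.\qquad\Box$$

## 6. Height bounds for points of low degree

In this section, $x$ is a non-cuspidal point of degree $d\le p^{1-\varepsilon}$ and height $h$, with $p$ large in terms of $\varepsilon$. Let $P$ be its Galois orbit, regarded both as a set and as a divisor. By Proposition 3.2, the underlying elliptic curve has no complex multiplication, and
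$$dh\gg p^2.\tag{18}$$

Let $H\subset G$ be the stabilizer of $P$, and $s$ its order. The image of $x$ on $X_0(p)$ has degree $d_0=d/s$. Put
$$Z=\bigcup_{b\in G}\langle b\rangle P\times\langle b\rangle P .$$
This is a disjoint union of $\#G/s$ translates of $P\times P$, and it satisfies the hypotheses of Theorem 4.3. The quantity $\langle t[y],[y']\rangle$ is unchanged when the same diamond operator is applied to $y$ and $y'$.

**Proposition 6.1.** *One has $\|[P]\|^2\le p^{-\varepsilon/3}\,dh$.*

**Proof.** We first find a set $\Sigma$ of at most $\log_2d$ primes such that every cyclic isogeny of degree $M>1$ between two conjugates of our curve has $M$ divisible by a prime of $\Sigma$.

For any $\Sigma$, being linked by an isogeny of degree prime to $\Sigma$ is a Galois-invariant equivalence relation on the conjugates of $j(x)$. Its classes therefore have equal size. If that size exceeds $1$, add to $\Sigma$ a prime dividing the degree of a nontrivial cyclic isogeny inside a class. As there is no complex multiplication, this splits the classes, and so at least halves their size. The process stops after at most $\log_2d$ steps.

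Take $u$, $w$ and $t=u-w$ as in Proposition 5.1. If $M>1$ and $\beta(M)\ne0$, the divisors $P$ and $T_M^0P$ are disjoint. For $M<p$, the points of $T_M^0P$ have height $O(h+\log M)=O(h)$. So (8) gives
$$\langle T_M^0[P],[P]\rangle\le C\psi(M)\,d^2h/n .$$
Since $\beta(1)=1$ and $\beta(M)\le0$ for $M>1$, we obtain
$$\langle u[P],[P]\rangle\ge\|[P]\|^2-p^{-1+o(1)}d^2h.\tag{19}$$

By (1) we have $w[P]=0$, so $u[P]=te_H[P]$. Lemma 2.3(b) gives $A(\pm te_H)\le p^{1+o(1)}$, and (4) gives $|te_H|^2\le p^{2+o(1)}/s$. Apply (11) to $te_H$ and $Z$, with $a=p^{1+\varepsilon/2}$. After division by $\#G/s$, this yields
$$\langle u[P],[P]\rangle\le C\,p^{-1+\varepsilon/2}d^2h+p^{2-\varepsilon/2+o(1)} .$$
We conclude by (18), (19) and $d\le p^{1-\varepsilon}$. $\Box$

We can now prove the main result.

**Theorem 6.2.** *Let $\varepsilon>0$ and let $p$ be a prime, large in terms of $\varepsilon$. Let $x$ be a non-cuspidal point of $X_1(p)$ of degree $d\le p^{1-\varepsilon}$, whose image on $X_0(p)$ has degree $d_0$. Then*
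$$p^2/d\ \ll\ h(x)\ \le\ d_0\,p^{1+\varepsilon}.$$

**Proof.** The lower bound is Proposition 3.2. For the upper bound, let $Z'$ be the set of pairs $(y,y')\in Z$ with $y'\notin Hy$. The group $H$ acts freely on $P$. By Lemma 3.3, which applies thanks to (18), and by Proposition 6.1,
$$\frac s{\#G}\sum_{(y,y')\in Z'}\langle-e_H[y],[y']\rangle=ds\,\|e_H[x]\|^2-\|[P]\|^2\ \ge\ \frac{dh}8 .$$

Apply (10) to $-e_H$ and $Z'$, with $a=cn/d$ for a small absolute constant $c$. This is allowed by Lemma 2.3(a), because $a\gg p^{1+\varepsilon}$. As $|e_H|^2\ll n/s$ and $s\le d$, Lemma 4.1 gives
$$-\bar V(a,-e_H)^3\le p^{2+o(1)}/s^2 .$$
Therefore
$$\frac{dh}8\le Cc\,dh+\frac{d^2}{s}\,p^{1+o(1)} .$$
Choosing $c$ so that $Cc\le1/16$, we get $h\le d_0\,p^{1+o(1)}$. $\Box$

**Corollary 6.3.** *Let $E$ be an elliptic curve over a number field $K$ of degree $d$, with a $K$-rational point of prime order $p$. Let $\varepsilon>0$.*

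*(a) One has $p\ll_\varepsilon d^{2+\varepsilon}$.*

*(b) If $h(j(E))\le d$ or $h(j(E))\ge d^{3+\varepsilon}$, then $p\ll_\varepsilon d^{1+\varepsilon}$.*

**Proof.** Choose $\eta$ small in terms of $\varepsilon$. We may assume that $p$ is large and that $d\le p^{1-\eta}$, since otherwise both conclusions hold. The corresponding point of $X_1(p)$ has degree at most $d$, so Theorem 6.2 gives
$$p^2/d\ll h(j(E))\le d\,p^{1+\eta}.$$
Hence $p^{1-\eta}\ll d^2$, which proves (a). It also follows that $d<h(j(E))<d^{3+\varepsilon}$, which proves (b). $\Box$

**Remark 6.4.** Proposition 6.1 holds throughout the range $d\le p^{1-\varepsilon}$, with no condition on the height. To obtain $p\ll d^{1+\varepsilon}$ for all elliptic curves, it would therefore suffice to prove $\|[P]\|^2\gg dh$ for $p^2/d\ll h\le d\,p^{1+\varepsilon}$. That statement no longer involves $L$-functions. Our argument does not reach it, because of the Gross–Schoen height in Lemma 4.1(b).

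## References

[Ab] D. Abramovich, A linear lower bound on the gonality of modular curves, *Int. Math. Res. Not.* (1996).

[BP] Yu. Bilu, P. Parent, Runge's method and modular curves, *Int. Math. Res. Not.* (2011).

[Bo] J.-B. Bost, Périodes et isogénies des variétés abéliennes sur les corps de nombres, *Astérisque* 237 (1996).

[Ci] Z. Cinkir, Zhang's conjecture and the effective Bogomolov conjecture over function fields, *Invent. Math.* 183 (2011).

[CCS] P. L. Clark, B. Cook, J. Stankewicz, Torsion points on elliptic curves with complex multiplication, *Int. J. Number Theory* 9 (2013).

[CS] H. Cohen, F. Strömberg, *Modular forms: a classical approach*, AMS, 2017.

[DR] P. Deligne, M. Rapoport, Les schémas de modules de courbes elliptiques, Lecture Notes in Math. 349 (1973).

[DwR] B. Dwork, P. Robba, On natural radii of $p$-adic convergence, *Trans. Amer. Math. Soc.* 256 (1979).

[Ed] B. Edixhoven, Special points on the product of two modular curves, *Compositio Math.* 114 (1998).

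[GR] É. Gaudron, G. Rémond, Nombre de petits points sur une variété abélienne (2025).

[HS] M. Hindry, J. Silverman, Sur le nombre de points de torsion rationnels sur une courbe elliptique, *C. R. Acad. Sci. Paris* 329 (1999).

[HL] J. Hoffstein, P. Lockhart, Coefficients of Maass forms and the Siegel zero, *Ann. of Math.* 140 (1994).

[IK] H. Iwaniec, E. Kowalski, *Analytic number theory*, AMS, 2004.

[JK] J. Jorgenson, J. Kramer, Bounding the sup-norm of automorphic forms, *Geom. Funct. Anal.* 14 (2004).

[Ka] K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, *Astérisque* 295 (2004).

[Me] L. Merel, Bornes pour la torsion des courbes elliptiques sur les corps de nombres, *Invent. Math.* 124 (1996).

[MU] P. Michel, E. Ullmo, Points de petite hauteur sur les courbes modulaires $X_0(N)$, *Invent. Math.* 131 (1998).

[Pa] P. Parent, Heights on squares of modular curves, with an appendix by P. Autissier, arXiv:1606.09553.

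[Ri] K. Ribet, Twists of modular forms and endomorphisms of abelian varieties, *Math. Ann.* 253 (1980).

[Tu] G. C. Țurcaș, On Serre's uniformity question and the Bombieri–Lang conjecture, arXiv:2612.13015.

[Vo] P. Vojta, Siegel's theorem in the compact case, *Ann. of Math.* 133 (1991).

[Ya] J. W. Yap, A new proof of Merel's uniform boundedness theorem, arXiv:2611.39721.

[Yu1] X. Yuan, Big line bundles over arithmetic varieties, *Invent. Math.* 173 (2008).

[Yu2] X. Yuan, Quantitativity in the Mordell conjecture, arXiv:2606.27129.

[Zh1] S. Zhang, Admissible pairing on a curve, *Invent. Math.* 112 (1993).

[Zh2] S. Zhang, Small points and adelic metrics, *J. Algebraic Geom.* 4 (1995).

[Zh3] S. Zhang, Gross–Schoen cycles and dualising sheaves, *Invent. Math.* 179 (2010).
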